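\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{definition}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\depth}{depth}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\be}{\mathbf e}
\newcommand{\sHom}{\mathcal Hom}

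\begin{document}
\title{On the singular support of the $p$-adic cohomology of the Lubin-Tate tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to an admissible mod $p$ representation of $\GL_n(F)$ or $D^\times$ a set of Higgs fields on the Fargues-Fontaine curve, and show that Scholze's functor moves this set by modifications of Higgs bundles. For all $n$, $p$ and $F$, this gives the optimal bound for the Gelfand-Kirillov dimension of each cohomology group outside the middle degree, and the optimal vanishing range above the middle degree in terms of depth.

Moreover, we prove stronger bounds for reductions of Banach representations with infinitesimal character. If such a reduction is Cohen-Macaulay of the expected dimension, it has no cohomology above the middle degree.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to determine how large the cohomology groups in Scholze's finiteness theorem can be, and when they vanish. Let $n\geq 2$, let $F/\Q_p$ be an extension of degree $d$ with ring of integers $\cO_F$, let $G=\GL_n(F)$, and let $D/F$ be the division algebra of invariant $1/n$. Unless stated otherwise, representations are smooth and over $\F_p$. An admissible representation $\pi$ of $G$ descends along the Gross-Hopkins period map to a sheaf $\cF_\pi$, and we put
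\[
J(\pi)=R\Gamma_{\mathrm{\acute et}}(\PP^{n-1}_C,\cF_\pi)\ ,\qquad J^i(\pi)=H^i(J(\pi))\ .
\]
By \cite[Theorems 1.1, 3.2]{S}, the $J^i(\pi)$ are admissible $D^\times$-representations, independent of the complete algebraically closed field $C$. They vanish for $i>2(n-1)$, and for $i>n-1$ if $\pi$ is injective over $\GL_n(\cO_F)$.

Better vanishing ranges for parabolic inductions are due to Ludwig, \cite{L}, Johansson-Ludwig, \cite{JL}, and Yi, \cite{Y}. Generic supersingular representations of $\GL_2(\Q_p)$ were treated by Hu-Wang, \cite{HW}. For general $\pi$, Hansen-Mann, \cite{HM}, prove that $\dim J^i(\pi)\leq\dim\pi+2n-2$, where $\dim$ is the Gelfand-Kirillov dimension.

To state our results, let $S^a$ be Kohlhaase's higher smooth duals, \cite{K}, and let $\depth\pi$ be the least $a$ with $S^a(\pi)\neq 0$. This is $n^2d$ minus the injective dimension of $\pi$ over a small open subgroup. One calls $\pi$ Cohen-Macaulay if $\depth\pi=\dim\pi$.

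\begin{thm}\label{A} Let $\pi$ be an admissible representation of $G$, let $1\leq j\leq n-1$, and put
\[
\beta_j=d\,\bigl(n(n-1-j)+1\bigr)\ .
\]
\begin{enumerate}
\item[(i)] Both $J^{n-1-j}(\pi)$ and $J^{n-1+j}(\pi)$ have dimension at most $\beta_j$.
\item[(ii)] If $\depth\pi>\beta_j$, then $J^i(\pi)=0$ for all $i\geq n-1+j$.
\end{enumerate}
Both statements are optimal: there is a Cohen-Macaulay $\pi$ of dimension $\beta_j$ for which both groups in {\rm (i)} have dimension $\beta_j$.
\end{thm}

Thus Scholze's vanishing above degree $n-1$ extends from injective representations to those of injective dimension less than $(2n-1)d$, and no further. Irreducible representations are expected to be much smaller than these, and the next result is aimed at them.

\begin{thm}\label{B} Assume that $\pi$ is a subquotient of $\Pi^\circ/p$, where $\Pi^\circ$ is the unit ball of an admissible unitary Banach representation of $G$ whose locally analytic vectors have an infinitesimal character. Then {\rm (i)} and {\rm (ii)} hold with
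\[
\beta_j=\tfrac d2\,\bigl(n(n-1)-j(j+1)\bigr)\ .
\]
In particular, if $\pi$ is Cohen-Macaulay of dimension $dn(n-1)/2$, then $J^i(\pi)=0$ for all $i>n-1$. These bounds are optimal in the same sense, except possibly when $d=j=1$.
\end{thm}

Both theorems come from a statement about supports. Let $X$ be the Fargues-Fontaine curve for $F$, and let $\omega$ be the pullback of $\cO(1)$ from the curve for $\Q_p$; it has degree $d$. A Higgs field on a vector bundle $\cE$ is a map $\Theta:\cE\to\cE\otimes\omega$. Let $\rho(\Theta)$ be the largest dimension of an eigenspace of $\Theta$ at the geometric generic point of $X$. Let $r(\Theta)$ be the residual transcendence degree of its field of definition.

For an admissible representation $\tau$ of $G$, resp. $D^\times$, we define a set $\Sigma(\tau)$ of Higgs fields on $\cO^n$, resp. $\cO(1/n)$. The maximum of $r$ on $\Sigma(\tau)$ is $\dim\tau$.

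\begin{thm}\label{C} Let $\pi$ be an admissible representation of $G$, and let $\Theta\in\Sigma(J^i(\pi))$. After an extension of the base field, there is an injection $\cO^n\hookrightarrow\cO(1/n)$ under which $\Theta$ or $-\Theta$ restricts to an element of $\Sigma(\pi)$. Moreover,
\[
i\geq n-\rho(\Theta)+\max(0,r(\Theta)-\dim\pi)\ .
\]
\end{thm}

The idea is that $\Theta$ defines characters of deep congruence subgroups of $D^\times$. After twisting by them, cohomology localizes, up to bounded torsion, on the eigenspaces of $\Theta(\infty)$ in $\PP^{n-1}$, where $\infty\in X$ is the point given by $C$. As $J(\pi)$ does not depend on $C$, we are free to choose $\infty$ generic.

\begin{rem} We do not prove that $J(\pi)\neq0$ for all $\pi\neq 0$, and below the middle degree we prove only dimension bounds. The bound $d(ni+1)$ in degree $i<n-1$ matches the growth exponent for Betti numbers of ball quotients which Marshall-Shin, \cite{MS}, derive from the endoscopic classification.
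\end{rem}

{\bf Acknowledgments.} Section \ref{Balls} is a characteristic $p$ counterpart of the geometric Sen theory of Pan and Rodr\'iguez Camargo, cf. \cite{RC}. With rational coefficients, that theory was used for vanishing below the middle degree by Lan-Pan, \cite{LP}. Lemma \ref{Flat} is modelled on flatness results of Schneider-Teitelbaum, \cite{ST}, and Ardakov-Wadsley, \cite{AW}. The idea that Casimir operators constrain the reduction modulo $p$ appears in Sorgdrager's work on $\GL_2$, \cite{So}. Higgs bundles on $X$ are also studied by Fong, \cite{Fo}, and Proposition \ref{Count} is the analogue of the classical dimension estimate for Hitchin fibres.

\section{Some rings of distributions}

In this section, $\Gamma$ is $G$ or $D^\times$, and accordingly $\fg$ is $M_n(\cO_F)$ or $\cO_D$. Fix a $\Z_p$-basis $e_1,\ldots,e_h$ of $\fg$, so $h=n^2d$. For $m\geq2$, let $\Gamma_m=1+p^m\fg$ and $\Lambda_m=\F_p[[\Gamma_m]]$, with maximal ideal $\mm$. The elements of $\Lambda_m$ are ordered power series in $Y_j=\exp(p^me_j)-1$, and $[Y_i,Y_j]\in\mm^{p^m}$. For $\tau$ admissible, $M=\tau^\vee$ is finitely generated, and $\dim_{\F_p}M/\mm^kM$ grows like $k^{\dim\tau}$.

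We use the following facts from \cite{K}, \cite[\S 3]{HM}. The derived smooth dual $S$ is an involution on bounded admissible complexes, and $S^a(\tau)^\vee=\Ext^{h-a}_{\Lambda_m}(M,\Lambda_m)$. One has $S^a(\tau)=0$ for $a>\dim\tau$, and $\dim S^a(\tau)\leq a$, with equality for $a=\dim\tau$.

A \emph{base field} is a complete algebraically closed extension $L$ of $\F_p((t))$. We write $R$ for its ring of integers, $k$ for its residue field, and $r(L)$ for the transcendence degree of $k$ over $\F_p$. The valuation satisfies $v(t)=1$, and $t^\sigma$ denotes an element of valuation $\sigma$, enlarging $L$ if necessary.

A \emph{point} is a $\Z_p$-linear map $\theta:\fg\to1+\mm_L$. Its coordinates are $y_j=\theta(e_j)-1$, and $r(\theta)$ is the value of $r$ on the base field that they generate. For fixed $N$ and large $m$, we get a character
\[
\chi_\theta:\Gamma_m\to(R/t^N)^\times\ ,\qquad 1+p^ma\mapsto\theta(a)\ .
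\]

Let $\sigma>0$, choose $0<\mu\leq\min(\sigma,v(y_1),\ldots,v(y_h))$, and let $m$ satisfy $p^m\mu>3\sigma$. Giving the $Y_j$ valuation $\mu$ defines a Banach algebra $\Lambda_m\widehat\otimes L$. Expand its elements as ordered series in $W_j=(Y_j-y_j)/t^\sigma$, and complete for the Gauss valuation in the $W_j$. The commutators $[W_i,W_j]$ have valuation $>\sigma$. Reordering monomials therefore shows that the unit ball
\[
\cD=\cD_{m,\sigma}(\theta)=R\langle W_1,\ldots,W_h\rangle
\]
is a ring, and that $\cD/t^\sigma$ is a commutative polynomial ring. The same applies if the variables have different radii between $\mu$ and $\sigma$.

\begin{lem}\label{Flat} Finitely generated $t$-torsion free $\cD$-modules are finitely presented. The ring $\cD[1/t]$ is noetherian, and flat over $\Lambda_m$ on both sides.
\end{lem}

\begin{proof} Modulo $t^\sigma$, such a module is finite over a polynomial ring and flat over $R/t^\sigma$, so it is finitely presented by \cite[I, 3.4.6]{RG}. The first assertion follows by completeness. Applying it to saturated ideals shows that $\cD[1/t]$ is noetherian.

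If all radii are $\mu$, flatness holds because a strict filtered free resolution stays exact under $\widehat\otimes L$. We now change the radii one at a time. Let $A\to A'$ be the map of Banach algebras given by $W_1=t^\eta W'$, where $\eta=\sigma-\mu$. The right $A$-module $A'$ is resolved by $t^\eta W'-W_1$ acting on $\widehat\bigoplus_aW'^aA$. So for a finitely generated $A$-module $E$, an element of $\mathrm{Tor}_1^A(A',E)$ is a null sequence $x_a\in E$ with $W_1x_0=0$ and $W_1x_a=t^\eta x_{a-1}$.

Choose a power $q$ of $p$ such that $x_0,\ldots,x_{q-1}$ generate $\sum Ax_a$. They are killed by $W_1^q$, and $\mathrm{ad}(W_1^q)=\mathrm{ad}(W_1)^q$. Hence $W_1^q$ is divisible by $t^{q\sigma}$ on the lattice that they generate. As $x_a=t^{-q\eta}W_1^qx_{a+q}$, we get $|x_a|\leq|x_{a+q}|$, so all $x_a$ vanish. The other side is symmetric.
\end{proof}

The monomials $Y^a$ with all $a_j<p$ are a basis of $\Lambda_m$ over $\Lambda_{m+1}$, and also of $\cD_{m,\sigma}(\theta)[1/t]$ over $\cD_{m+1,p\sigma}(\theta^p)[1/t]$. Using the Frobenius of $L$, it follows that the condition below does not depend on $m$, and is invariant under $\theta\mapsto\theta^p$.

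\begin{definition} The singular support $\Sigma(\tau)$ consists of the points $\theta$ such that $\cD_{m,\sigma}(\theta)[1/t]\otimes_{\Lambda_m}\tau^\vee\neq0$ for all $\sigma$.
\end{definition}

By flatness, the support of a subquotient of $\tau$ lies in $\Sigma(\tau)$, and $\Sigma(S^a\tau)\subset\Sigma(\tau)^{-1}$. To produce points, we use the following observation.

\begin{lem}\label{Perturb} Let $P_2\to P_1\to P_0$ be a complex of flat modules over a valuation ring of rank one, and let $a,b$ be nonzero elements with $v(a)<v(b)$. If $a$ kills $H_1(P/b)$ but not $H_0(P/b)$, then $H_0(P)$ is not torsion.
\end{lem}

\begin{proof} The $b$-torsion of $H_0(P)$ is a quotient of $H_1(P/b)$, so it is killed by $a$. As $v(a)<v(b)$, all torsion in $H_0(P)$ is then killed by $a$.
\end{proof}

\begin{prop}\label{Dim} If $\tau\neq0$, then $\dim\tau=\max\{r(\theta)\mid\theta\in\Sigma(\tau)\}$.
\end{prop}

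\begin{proof} Let $\delta=\dim\tau$, and assume first that $r(\theta)>\delta$. For the field $\F_p(y,t)$, rational rank plus residual transcendence degree is at least $\delta+2$. By Abhyankar's inequality, it is at least $\delta+1$ for $\F_p(y)$. So there are $f_0,\ldots,f_\delta\in\F_p[Y]$ such that the monomials in the $f_i(y)$ are orthogonal over $\F_p$. Take $\sigma>\max v(f_i(y))$, and an integer $c>\sigma/\mu$.

Let $w\in M$. Comparing growth rates, for $l$ large there is a nonzero polynomial $\Phi$ over $\F_p$ of degree $\leq l$ such that some element of $\Phi(f_0,\ldots,f_\delta)+\mm^{cl}$ kills $w$. In $\cD[1/t]$, this element is the constant $\Phi(f(y))$ plus terms of larger valuation, so it is a unit. Thus $\theta\notin\Sigma(\tau)$.

For the converse, let $L$ be the Hahn series field $k((t^{\mathbb R}))$ with $k$ large. Call the disc $(y,\sigma)$ \emph{occupied} if $M^+=(\cD\otimes M)/\text{torsion}$ is nonzero. Then $\overline M=M^+\otimes_Rk$ is a nonzero finitely generated $k[W]$-module.

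We claim that if $a\in k^h$ lies in the support of $\overline M$, then $(y+t^\sigma a,\sigma+\eta')$ is occupied for small $\eta'>0$. We may assume $a=0$. By Lemma \ref{Flat} and Nakayama's lemma, the first three terms $\overline P$ of a finite free resolution of $\overline M$ lift to the first three terms $P$ of a resolution of $M^+$. For some $0<\eta\leq\sigma$, we have $P/t^\eta=\overline P\otimes_kR/t^\eta$. If $\cD'$ is the ring of the smaller disc, then
\[
\cD'\otimes P\equiv R[W/t^{\eta'}]\otimes_{k[W]}\overline P\pmod{t^\eta}\ .
\]
Let $c$ be an Artin-Rees constant for $\overline P$ and the ideal $(W)$. For the complex on the right, $t^{c\eta'}$ kills $H_1$ and the torsion of $H_0$, and $H_0$ surjects onto $R$. Lemma \ref{Perturb} gives the claim if $2c\eta'<\eta$.

Next, a decreasing chain of occupied discs with bounded $\sigma$ has an occupied intersection. Indeed, the intersection is a disc, by spherical completeness. If it is not occupied, a presentation matrix $A$ of $M$ satisfies $v(BA-1)>0$ for some polynomial matrix $B$. This persists for slightly smaller $\sigma$, which is a contradiction.

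For the disc $(0,1)$, the module $\overline M$ surjects onto $\mathrm{gr}_\mm M\otimes k$, whose support contains a point $a$ of transcendence degree $\delta$. By the above, a maximal chain of occupied discs inside $(ta,1+\eta')$ shrinks to a point $\theta$. It lies in $\Sigma(\tau)$, and $y/t$ reduces to $a$.
\end{proof}

\begin{prop}\label{Detect} Let $\tau$ be admissible, and let $\theta$ be a point.
\begin{enumerate}
\item[(i)] If $\theta\in\Sigma(\tau)$, then for each $N$ and large $m$, the $R/t^N$-module $(\tau\otimes\chi_\theta)^{\Gamma_m}$ is faithful.
\item[(ii)] If $\theta\notin\Sigma(\tau)$, there are an $s$ and a neighborhood of $\theta$ in the Berkovich open polydisc over $\F_p((t))$ with the following property. For each $N$ and large $m$, the element $t^s$ kills $H^*(\Gamma_m,\tau\otimes\chi_{\theta'}\otimes E)$ for all $\theta'$ in this neighborhood and all $R/t^N$-modules $E$.
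\end{enumerate}
\end{prop}

\begin{proof} For (i), take $\sigma=N$. The group $\Gamma_m$ acts by $\chi_\theta$ on the flat $R/t^N$-module $M^+/t^N$, and some element of $M$ is nonzero in $\overline M$. So the $\chi_\theta$-coinvariants of $M\otimes R/t^N$ are faithful. They are finitely presented, with dual $(\tau\otimes\chi_\theta)^{\Gamma_m}$.

For (ii), choose an integer $\sigma$ and a level $m_0$ with $\cD[1/t]\otimes M=0$. Let $P$ be a finite free resolution of $M$ over $\Lambda_{m_0}$, with differential $\partial$. By flatness, $\cD[1/t]\otimes P$ is contractible, and this holds already over the completed residue field of $\theta$. Approximate a contraction by a homotopy $\eta$ whose entries are polynomials in $Y$, with coefficients that are analytic functions near $\theta$. For $\theta'$ in a neighborhood of $\theta$, the map $\Phi=\partial\eta+\eta\partial$ then satisfies $v(\Phi-1)>0$, and $t^c\eta$ has integral coefficients for a fixed $c$.

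Let $q=p^{m-m_0}$, and extract $q$-th roots of all coefficients. Now $v(\Phi-1)>0$ for the Gauss valuation in which $Z_j=Y_j-y_j'^{1/q}$ has valuation $\sigma/q$. By Shapiro's lemma, the cohomology is computed by $\Hom(P,Q)\otimes E$, where $Q$ is the quotient of $\Lambda_{m_0}\otimes R/t^N$ by the left ideal generated by the $Z_j^q$.

Put $s_0=h\sigma+c$, and consider a monomial $\lambda Z^b$ of valuation $\geq s_0$ in a term of $\Hom(P,Q)$. If some $b_j\geq q$, it is zero up to terms of larger valuation. Otherwise $v(\lambda)\geq c$, and it lies in the image of $t^c\Phi$ up to such terms. By successive approximation, $t^{s_0}$ kills the cokernel of $t^c\Phi$. As $Q$ is finite free over $R/t^N$, elementary divisors give in each degree a map whose composites with $t^c\Phi$, in both orders, are $t^{s_0}$. Since $t^c\Phi$ is null-homotopic, $t^{2s_0}$ kills the cohomology.
\end{proof}

\section{Higgs fields}

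In this section, we interpret points as Higgs fields, and count their parameters. We use the classification of vector bundles on $X=X_L$ freely, cf. \cite{FF}. Let $\cE=\cO^n$ if $\Gamma=G$, and $\cE=\cO(1/n)$ if $\Gamma=D^\times$. The identification $1+\mm_L=B^{\varphi=p}$ and the trace form give
\[
\Hom_{\Z_p}(\fg,1+\mm_L)=\fg[1/p]\otimes_FH^0(X,\omega)=\Hom(\cE,\cE\otimes\omega)\ .
\]
We write $\Theta$ for the Higgs field corresponding to $\theta$, and identify the two. For a closed point $\infty\in X$ with residue field $C$, let $\theta_\infty=\log\theta^\sharp:\fg\otimes_{\Z_p}C\to C$. On the factor $\fg\otimes_{\cO_F}C$, this is the trace pairing with $\Theta(\infty)$.

\begin{lem}\label{Param} Let $\mathcal V$ be a coherent sheaf of degree $e$ on $X_L$ without negative slopes.
\begin{enumerate}
\item[(i)] Any section of $\mathcal V$ over a larger base field is defined over an intermediate base field $L'$ with $r(L')\leq r(L)+e$.
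\item[(ii)] There are $L'\supset L$ with $r(L')=r(L)+e$ and a section over $L'$ which is defined over no smaller intermediate base field.
\end{enumerate}
\end{lem}

\begin{proof} If $e=0$, then $\mathcal V$ is trivial, and its sections do not depend on the base field. Otherwise there is a subsheaf $\mathcal V'$ of the same kind whose quotient has length one, and $H^1(X,\mathcal V')=0$. A section of the quotient is one element of an untilt. Adjoining it raises $r$ by at most one, and by exactly one for a Gauss point. Lift it to $\mathcal V$ over the resulting field, and apply induction to $\mathcal V'$.
\end{proof}

We call the sections in (ii) generic. If $u_1$ is generic and $u_0$ is defined over $L$, then $u_0+cu_1$ is generic for all $c\in F^\times$. So if a determinant is nonzero on some section over $L$, it is nonzero on some generic section. Closed points of $X$ are nonzero sections of $\cO(1)$ up to $F^\times$, so the lemma applies to them with $e=1$.

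\begin{prop}\label{Count} Let $P_s\mid\cdots\mid P_1$ be the invariant factors of $\Theta$ at the generic point of $X$, of degrees $1\leq n_s\leq\cdots\leq n_1$; thus $s=\rho(\Theta)$. Assume that they are defined over the base field $L_0\subset L$. Then
\[
r(\Theta)\leq r(L_0)+\frac d2\Bigl(n^2-\sum_j(2j-1)n_j\Bigr)\ .
\]
\end{prop}

\begin{proof} As $P_j$ divides the characteristic polynomial, its $a$-th coefficient is a section of $\omega^a$. Regard $\cE$ as a module over $\mathcal A=\mathrm{Sym}(\omega^{-1})$, and let $\mathcal A_j=\mathcal A/P_j=\bigoplus_{0\leq a<n_j}\omega^{-a}$. For $N$ large, the bundles $\mathcal H_j=\sHom_{\mathcal A}(\cE,\mathcal A_j(N))$ have positive slopes. Starting from the field of definition of $\Theta$, choose a generic section of $\bigoplus\mathcal H_j$ which gives an injection
\[
u:\cE\to\cE'=\bigoplus_j\mathcal A_j(N)\ .
\]
Its cokernel $T$ is torsion, supported at points $x_1,\ldots,x_l$. Next, choose a generic isomorphism $\iota$ from $T$ to a direct sum $T_0$ of sheaves $\cO/\mm_{x_i}^a$. Let $e$ be the length of $\sHom(T_0,T_0)$. The triple $(\Theta,u,\iota)$ has a smallest field of definition $L'$, and
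\[
r(L')=r(\Theta)+\sum_j\deg\mathcal H_j+e\ .
\]

We bound $r(L')$ by building this triple from $L_0$. The points $x_i$ raise $r$ by at most $l$. The induced map $T_0\to T_0\otimes\omega$ raises it by at most $e-l$, because its trace on the fibre at $x_i$ is a sum of roots of $P_1(x_i)$, and so is already defined. The $\mathcal A$-linear map $\cE'\to T_0$ raises it by at most $\sum_jl_j$, where $l_j$ is the length of $T[P_j]$, or equivalently of $T/P_j$.

Over the field so obtained, the kernel of $\cE'\to T_0$ is semistable, hence isomorphic to $\cE$. As $\mathrm{Aut}(\cE)$ does not depend on the base field, the triple $(\Theta,u,\iota)$ is defined there. Thus
\[
r(\Theta)\leq r(L_0)+\sum_j(l_j-\deg\mathcal H_j)\ .
\]

Let $n_{ij}=\min(n_i,n_j)$, and let $\cE_j$ be the torsion free quotient of $\cE/P_j$, which has rank $\sum_in_{ij}$. Duality for $\mathcal A_j$ gives $\mathcal H_j=\cE_j^\vee\otimes\omega^{1-n_j}(N)$. Also $l_j=\deg(\cE'/P_j)-\deg\cE_j$. Therefore
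\[
l_j-\deg\mathcal H_j=d\sum_i\Bigl(n_{ij}(n_j-1)-\binom{n_{ij}}2\Bigr)\ .
\]
The sum over $j$ is $d\sum_j\binom{n_j}2+d\sum_{i<j}n_j(n_i-1)$, which equals $\frac d2(n^2-\sum_j(2j-1)n_j)$.
\end{proof}

\begin{cor}\label{Bounds} Assume that $\rho(\Theta)>j\geq1$. Then $r(\Theta)\leq d(n(n-1-j)+1)$. If $\Theta$ is nilpotent, then $r(\Theta)\leq\frac d2(n(n-1)-j(j+1))$.
\end{cor}

\begin{proof} In the nilpotent case, we can take $r(L_0)=0$, and $\sum(2i-1)n_i\geq n+s(s-1)$. In general, let $m_i$ be the degree of $P_i/P_{i+1}$, where $P_{s+1}=1$. Then $n=\sum im_i$ and $\sum(2i-1)n_i=\sum i^2m_i$. By Lemma \ref{Param}, we can take $r(L_0)\leq\frac d2\sum m_i(m_i+1)$. Put $m'_s=m_s-1$, and $m'_i=m_i$ for $i<s$. As $s\geq2$,
\[
\frac2d\,r(\Theta)\leq n^2+\sum m_i(m_i+1-i^2)\leq n^2+\sum m_i'^2+2-s^2\ .
\]
Since $\sum m_i'^2\leq(n-s)^2$, we get $r(\Theta)\leq d(n(n-s)+1)$.
\end{proof}

\begin{prop}\label{Nilp} If $\pi$ is as in Theorem \ref{B}, then all elements of $\Sigma(\pi)$ are nilpotent.
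\end{prop}

\begin{proof} We may assume $\pi=\Pi^\circ/p$, and regard $\Pi$ as a representation over $\Q_p$. Suppose that $\theta\in\Sigma(\pi)$ is not nilpotent, and choose $\infty$ with $\Theta(\infty)$ not nilpotent. Then some homogeneous invariant polynomial of positive degree over $\Q_p$ is nonzero at $\theta_\infty$. Lift it to the center of $U(\fg[1/p])$. A suitable monic polynomial $z$ in this lift kills $\Pi^{\mathrm{la}}$. Its symbol $\bar z$, of degree $l$ say, satisfies $\bar z(\theta_\infty)\neq0$.

Fix a large $\sigma$ and a corresponding $m$, and let $q$ be a large power of $p$. Let $\cD_q=\cD_{m,\sigma/q}(\theta^{1/q})$. Define $\widetilde\cD_q=\cO_C\langle W\rangle$ in the same way from $\Z_p[[\Gamma_m]]$, using
\[
W_j=\bigl(\exp(p^me_j)-(\theta(e_j)^{1/q})^\sharp\bigr)/(t^{\sigma/q})^\sharp\ .
\]
For $q$ large, this is a ring, and $\widetilde\cD_q/p^{1/2}=\cD_q/(p^\flat)^{1/2}$.

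Let $P$ be a finite free resolution of $M^\circ=\Hom(\Pi^\circ,\Z_p)$, so that $P/p$ resolves $\pi^\vee$. By Lemma \ref{Flat}, some $t^c$ kills $H_1$ and the torsion of $H_0$ for the complex $\cD_1\otimes P/p$. By Frobenius, $t^{c/q}$ does so for $\cD_q\otimes P/p$. As $\theta\in\Sigma(\pi)$, Lemma \ref{Perturb} shows that $\widetilde\cD_q[1/p]\otimes M^\circ\neq0$ for $q$ large.

The distribution algebra of $\Gamma_m$ maps to $\widetilde\cD_q[1/p]$. The image of $z$ is central, and kills this module by \cite[Theorem 7.1]{ST}. But $qp^me_j=\log(\exp(p^me_j)^q)$ tends to $\theta_\infty(e_j)$ in $\widetilde\cD_q[1/p]$ as $\sigma\to\infty$, uniformly in $q$. So $(qp^m)^lz$ is close to $\bar z(\theta_\infty)$, and hence invertible. This is a contradiction.
\end{proof}

\section{Small balls: The key geometric input}\label{Balls}

From now on, $K_m\subset G$ and $H_m\subset D^\times$ denote the groups $\Gamma_m$, and $K_0=\GL_n(\cO_F)$. Fix a point $\theta$ for $D^\times$ and a point $\infty\in X_L$, whose residue field $C$ we regard as an extension of $\breve F$.

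The sheaf $\cO^{\flat+}/t^N$ is a Frobenius twist of a quotient of $\cO^+/p$, so it lives on the \'etale site. Let $\B_i$ be the sheaf $B^{\varphi=p^i}$, so that $\B_1=1+\cO^{\flat\circ\circ}$. Let $\be\in\B_1$ correspond to a generator $\epsilon$ of $\Z_p(1)$. The sections of $\B_2$ vanishing at $\infty$ are those of $\be\B_1$.

We recall the geometry from \cite[\S\S 6, 7]{SW}. The Lubin-Tate and Drinfeld towers have the same limit $\cM$. A point $u\in\cM$ is a modification $\cO^n\subset\cE=\cO(1/n)$ at $\infty$. Its periods $x(u)\in\PP^{n-1}$ and $z(u)\in\Omega$ are the image and the kernel of the map on fibres at $\infty$. On the Drinfeld side, $u$ is a special formal $\cO_D$-module $\cG_0$, with a generator $\upsilon$ of its Tate module $T_0$ and a quasi-isogeny modulo $p$ to a fixed group. The modification attached to $\cG_0$ is $\sHom(\cE,\cE)\subset\sHom(\cO^n,\cE)$.

Restricting $\Theta$ gives a meromorphic Higgs field $\Theta_u$ on $\cO^n$. It has no pole exactly when $x(u)$ lies in the fixed locus $Z\subset\PP^{n-1}$ of $\Theta(\infty)$. Passing between left and right actions may invert the characters below, so we always allow both signs.

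Call an affinoid $U\subset\PP^{n-1}$ \emph{small} if it lifts to a rational subset of a closed polydisc in Lubin-Tate space. The preimage $U_\infty\subset\cM$ of the lift is a $K_0$-torsor over $U$, stable under some $H_{m_0}$. The preimages of closed polydiscs and of rational subsets of $\Omega$ give two exhaustions by affinoid perfectoids of the part of $\cM$ of a given height. So $U_\infty$ is also rational in a member of the second one. After increasing $m_0$, each $V_m=U_\infty/H_m$, $m\geq m_0$, is therefore a smooth affinoid with good coordinates in the sense of \cite[\S 3]{S}.

The map $V=V_{m_0}\to\Omega\subset\mathbb A^{n-1}$ is \'etale. For $k_0$ large, translation by the polydisc of radius $|p|^{k_0}$ lifts to an action on $V$ which is trivial on $\cO^+(V)/p$, and whose orbits lie in affine charts of Drinfeld's formal model. Let $B_m$ be the polydisc of radius $|p|^{k_0+m+2}$. For a geometric point $u\in U_\infty(C')$, let $B=B_m(u)$ be the $B_m$-orbit of its image in $V$, and write $A_0=\cO^+(B)=\cO_{C'}\langle w_1,\ldots,w_{n-1}\rangle$. The universal group $\cG/A_0$ is congruent to $\cG_0$ modulo $p^{m+2}$.

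By quasicompactness, there is a constant $c$ such that for all $u$ and all large $m$, the group $K_{m+c}$ preserves $B$ and acts trivially on $A_0/p$, and $p^cM_n(\cO_F)$ acts by endomorphisms of $\cG_0$ modulo $p^2$.

Let $A$ be the completed integral closure of $A_0$ in a universal pro-finite \'etale cover of $B$. The fundamental group of $B/K_{m+c}$ consists of pairs $\gamma=(\phi,g)$, where $g=1+p^{m+c}a$ and $\phi$ is an automorphism of $A$ lifting the action of $g$. The universal covers of $\cG$ and $\cG_0$ agree, and $\gamma$ acts as $g\circ\phi$ on
\[
\widetilde T=\ker\bigl(\widetilde\cG(A)\to\cG(A/p^2)\bigr)\ .
\]
This group contains both $T_0$ and $T=T_p\cG(A)$. The action on $T$ is the monodromy.

Let $\mathrm{Fil}$ be the Hodge filtration of $\cG_0$. Let $\alpha:T_0\to\mathrm{Fil}$ and $\iota:\Lie\cG_0\to T_0\otimes\cO_{C'}$ be the Hodge-Tate maps, and let $\kappa_i:\mathrm{Fil}\to\Lie\cG_0$ be the Kodaira-Spencer maps of the coordinate vector fields on $\Omega$, scaled by $p^{k_0}$. We identify $T_0=\cO_D$ using $\upsilon$. By the Kodaira-Spencer isomorphism, the elements $\xi_i=\iota\kappa_i\alpha(\upsilon)$ form a basis of the nilradical of the stabilizer of $x(u)$ in $D\otimes_FC'$. They are analytic functions of $u$, and the $\theta_\infty(\xi_i)$ all vanish exactly when $x(u)\in Z$.

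\begin{lem}\label{Mono} There is an element $b\in\widetilde T$ whose logarithm for $\cG_0$ is $p^2\sum w_i\kappa_i\alpha(\upsilon)$. There is a generator $\upsilon'\equiv\upsilon\bmod p^m\widetilde T$ of $T$ such that $\gamma\upsilon'=(1+p^mc_\gamma)\upsilon'$, where $c_\gamma\in\cO_D$ satisfies
\[
c_\gamma\upsilon\equiv p^ca\upsilon+\phi b-b\pmod{p^m\widetilde T}\ .
\]
\end{lem}

\begin{proof} Split the Hodge filtration of $\cG_0$. By Grothendieck-Messing theory, that of $\cG$ is the graph of a map $\nu\equiv p^{m+2}\sum w_i\kappa_i\bmod p^{2m+2}$. The quasi-logarithm of \cite[\S 3.2]{SW} is the same for $\cG$ and $\cG_0$, and is integral on $\widetilde T$. Write it as $(\alpha,\ell_0)$ with respect to the splitting. The logarithms for $\cG_0$ and $\cG$ are then $\ell_0$ and $\ell=\ell_0-\nu\alpha$. Both map $\widetilde T$ onto $p^2\Lie\cG_0\otimes A$, with kernels $T_0$ and $T$.

In particular, $b$ exists, and $\ell(\upsilon+p^mb)$ is divisible by $p^{2m+2}$. So $\upsilon'=\upsilon+p^mb+p^{2m}b'$ lies in $T$ for some $b'\in\widetilde T$. As $T$ and $T_0$ are saturated of the same rank, $\upsilon'$ is a generator. Finally,
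\[
\gamma\upsilon'-\upsilon'\equiv p^m(p^ca\upsilon+\phi b-b)\pmod{p^{2m}\widetilde T}\ .\qedhere
\]
\end{proof}

Thus $B$ lifts $K_{m+c}$-equivariantly to $V_m$ through $u$. On this lift, $\chi_\theta$ is the local system $\gamma\mapsto\theta(c_\gamma)$. Compose the Weil pairing $\widetilde T\to T_0\otimes\B_1(A)$ with $\theta$ and multiplication, to get $\Psi:\widetilde T\to\B_2(A)$. On $T_0$ we have $\Psi=\be\theta$. In additive notation, the lemma gives
\begin{equation}\label{Key}
\begin{aligned}
\be\,\theta(c_\gamma)&=\Psi(p^ca\upsilon)+\phi\Psi(b)-\Psi(b)+p^m\Psi(\lambda_\gamma)\ ,\\
\Psi(b)(\infty)&=p^2\sum_iw_i\,\theta_\infty(\xi_i)\ ,
\end{aligned}
\end{equation}
with $\lambda_\gamma\in\widetilde T$. The Weil pairing sends $a\upsilon$ to $\be$ times the meromorphic endomorphism of $\cE$ induced by $a$. So if $x(u)\in Z$, then $a\mapsto\Psi(a\upsilon)/\be$ is the point for $G$ with Higgs field $\Theta_u$.

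We need two facts about the polydisc $B$. Let $\mu=\epsilon-1$, and let $\widetilde B$ be the perfectoid polydisc $\{|T_i-1|\leq|\mu|\}\subset\B_1^{n-1}$. The functions $\log T_i^\sharp$ make it a $\Z_p^{n-1}$-torsor over the polydisc of radius $|p|^{p/(p-1)}$, which we identify with $B$ by scaling. The generator $\gamma_i$ multiplies $T_i$ by $\epsilon$.

\begin{lem}\label{Disc} \leavevmode
\begin{enumerate}
\item[(i)] Let $\vartheta_i\in\B_1(C')$, with $\max_i|\vartheta_i(\infty)|\geq c_0>0$. Twist $\cO^{\flat+}/t^N$ by the character $\gamma_i\mapsto\vartheta_i$. Its cohomology on $B$ is killed by $t^s$, where $s$ depends only on $c_0$.
\item[(ii)] An automorphism of $B$ which is trivial on $A_0/p$ acts almost trivially on $H^*(B,\cO^{\flat+}/t^N)$, for every $N$.
\end{enumerate}
\end{lem}

\begin{proof} In (i), the cohomology is almost computed by the Koszul complex of the $\vartheta_i\gamma_i-1$ on $\cO^{\flat+}(\widetilde B)/t^N$. Say $|\vartheta_1(\infty)|\geq c_0$. It is enough to invert $(\vartheta_1\gamma_1-1)^p=\vartheta_1^p\gamma_1^p-1$ on $\cO^\flat(\widetilde B)$, with a bound on the norm. Evaluation at $\infty$ is continuous and kills $\epsilon$. So $|\vartheta_1^p\epsilon^l-1|\geq c_1$ for all $l\in\Z[1/p]$, where $c_1>0$ depends only on $c_0$.

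Choose a power $q$ of $p$ with $|\mu|^q<c_1$. Let $W=((T_1-1)/\mu)^q$, and let $E$ be the ring of functions in the other variables. Up to a factor $|\mu|^q$ in the norms,
\[
\cO^\flat(\widetilde B)=\widehat\bigoplus_{l\in\Z[1/p]\cap[0,q)}T_1^l\,E\langle W\rangle\ .
\]
As $\gamma_1^pW=\epsilon^{pq}W+\mu^{(p-1)q}$, our operator is the scalar $\vartheta_1^p\epsilon^{pl}-1$ on the $l$-th summand, up to an operator of norm $\leq|\mu|^q$. This proves (i).

In (ii), we may assume by Frobenius that the exponent $N$ is so small that $t^N$ divides $p^\flat$. Let $\Delta$ be the prismatic cohomology of $A_0$ over $A_{\inf}$. By \cite[Corollary 8.11]{BS}, our complex is almost the colimit along Frobenius of the $\Delta/(p,t^{N/p^l})$. By the Hodge-Tate comparison, \cite[Theorem 6.3]{BS}, their cohomology groups are quotients of the modules of differential forms on $A_0/p$. On these, the action is trivial.
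\end{proof}

\begin{prop}\label{Local} Let $\pi$ be an admissible representation of $G$, and let $u_0$ be a point of the Berkovich space of $U_\infty$. Assume that $x(u_0)\notin Z$, or that neither of $\pm\Theta_{u_0}$ lies in $\Sigma(\pi)$. Then there are an $s$ and a neighborhood of $u_0$ such that for each $N$ and large $m$, the element $t^s$ kills
\[
H^*\bigl(B_m(u)/K_{m+c},\ \pi\otimes\chi_\theta\otimes\cO^{\flat+}/t^N\bigr)
\]
for all geometric points $u$ in this neighborhood.
\end{prop}

\begin{proof} Assume first that $x(u_0)\notin Z$, so that $\max_i|\theta_\infty(\xi_i)|$ is bounded below near $u_0$. Choose $\vartheta_i\in\B_1(C')$ such that $\Psi(b)-\sum\vartheta_iT_i\in\B_2(A)$ vanishes at $\infty$, and write this difference as $\be f$. Then $\max_i|\vartheta_i(\infty)|$ is bounded below as well. If $g=1$, we have $\lambda_\gamma\in T_0$, so the last term of \eqref{Key} does not affect the character modulo $t^N$ for large $m$. Thus the unit $f$ identifies $\chi_\theta\otimes\cO^{\flat+}/t^N$ on $B$ with the sheaf of Lemma \ref{Disc} (i). Hochschild-Serre for $K_{m+c}$ finishes this case.

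Now let $x(u_0)\in Z$, and let $\sigma$ be large. For $u$ close to $u_0$, the $\theta_\infty(\xi_i)$ are small. So there is a point $\theta'\equiv\theta\bmod t^\sigma$ over $C'^\flat$ with $\theta'_\infty(\xi_i)=0$ for all $i$. Apply \eqref{Key} to $\theta'$. All its terms are now divisible by $\be$. The quotient $\Psi(\lambda_\gamma)/\be$ lies in a fixed closed subdisc of $\B_1$, because $(\theta',\lambda_\gamma)$ ranges over a closed subspace of a fixed closed polydisc. For large $m$, the unit $\Psi(b)/\be$ therefore gives a $K_{m+c}$-equivariant isomorphism
\[
\chi_\theta\otimes\cO^{\flat+}/t^\sigma\cong\chi_\vartheta\otimes\cO^{\flat+}/t^\sigma\ ,
\]
where $\chi_\vartheta$ is the character of $K_{m+c}$ attached to the Higgs field $\vartheta=\pm p^c\Theta'_u$.

This Higgs field depends continuously on $(u,\theta')$. For $\sigma$ large and $u$ close to $u_0$, it lies in the neighborhood of $\pm p^c\Theta_{u_0}$ given by Proposition \ref{Detect} (ii). By Lemma \ref{Disc} (ii) and Hochschild-Serre, the cohomology with coefficients modulo $t^\sigma$ is then killed by $t^{s_1}$, where $s_1$ does not depend on $\sigma$. Fix such a $\sigma>s_1$.

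For $N\geq\sigma$, represent the cohomology by a complex of flat $R/t^N$-modules whose reduction computes the cohomology modulo $t^\sigma$. If $t^ax$ is a cycle and $s_1\leq a\leq N-\sigma$, then $x$ is a cycle modulo $t^\sigma$. So $t^{s_1}x=\partial y+t^\sigma x'$, and $t^ax$ is cohomologous to $t^{a+\sigma-s_1}x'$. Iterating shows that $t^{s_1+\sigma}$ kills the cohomology.
\end{proof}

\section{Transfer of supports}

In this section, we prove Theorem \ref{C}. We use the duality theorem of Hansen-Mann, \cite[Theorem 1.2]{HM}: for a bounded admissible complex $\pi$, ignoring Tate twists,
\begin{equation}\label{Duality}
S(J(\pi))\cong J(S\pi)[2n-2]\ .
\end{equation}
Call a family of modules indexed by $(N,m)$ \emph{bounded} if there is an $s$ such that, for each $N$, they are killed by $t^s$ for large $m$.

Let $\theta\in\Sigma(J^i(\pi))$ and $\rho=\rho(\Theta)$. We may assume that $i$ is minimal with this property. By Proposition \ref{Detect} and Hochschild-Serre, $H^i(H_m,J(\pi)\otimes\chi_\theta)$ is not bounded. By Poincar\'e duality for $H_m$ and \eqref{Duality}, neither is
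\begin{equation}\label{Big}
H^{h+2n-2-i}\bigl(H_m,J(S\pi)\otimes\chi_\theta^{-1}\bigr)\ .
\end{equation}

Start from the field of definition of $\theta$, and adjoin a generic point $\infty$ of $X$ in the sense of Lemma \ref{Param}. This gives a base field $L$ with $r(L)=r(\theta)+1$, and an untilt $C$. The finitely many points of $X$ at which the largest eigenspace of $\Theta$ jumps are defined over the field of $\theta$, so $\infty$ is not among them. Hence $\dim Z=\rho-1$. By the independence of $C$ and the comparison theorem in \cite[Theorem 3.2]{S}, the group \eqref{Big} is almost the cohomology of $\PP^{n-1}_C/H_m$ with coefficients in
\[
\cF=\cF_{S\pi}\otimes\chi_\theta^{-1}\otimes\cO^{\flat+}/t^N\ .
\]

\begin{lem}\label{Amp} If $U$ is small, then $H^a(U/H_m,\cF)$ is almost zero for $a>h+n-1$ and $m\geq m_0$.
\end{lem}

\begin{proof} Over $K_2$, the representation $\pi$ has a resolution in degrees $[0,h]$ by finite sums of the regular representation. Hence $S\pi$ is an iterated extension of such sums placed in degrees $[0,h]$. By \cite[Lemma 5.6]{S2} and d\'evissage, the cohomology of $\chi_\theta^{-1}\otimes\cO^{\flat+}/t^N$ on $V_m$ is almost zero above degree $n-1$. This gives the bound for $V_m/K_2$.

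Now twist $\cF$ on $V_m/K_0=U/H_m$ by finite-dimensional representations of $K_0/K_2$. By the same lemma applied to $U$, the cohomology is almost zero above degree $2h+n-1$ for all such twists. In the largest degree in which it is not always almost zero, it is right exact in the twist. So it is not almost zero for the regular representation, and this degree is at most $h+n-1$.
\end{proof}

Call $u\in U_\infty$ \emph{bad} if the conclusion of Proposition \ref{Local} fails at $u$ for $\theta^{-1}$ and some $S^a(\pi)$. The bad points form a closed subset of the Berkovich space. If $u$ is bad, then $x(u)\in Z$, and one of $\pm\Theta_u$ lies in $\Sigma(\pi)$.

Choose an admissible blow-up $\mathfrak X$ of $\PP^{n-1}_{\cO_C}$ covered by finitely many affine opens with small generic fibres $U$. Let $\mathrm{sp}$ be the specialization map. For $m_0$ large, $H_{m_0}$ acts trivially on $\mathfrak X$ modulo $p$, and the functions on each chart come modulo $p$ from $\cO^+(V)$. Each principal open of a chart then has small generic fibre $U'$, and Lemma \ref{Amp} applies to it with the same $m_0$. The corresponding open $V'\subset V$ is stable under $B_m$.

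Let $\mathfrak Y\subset|\mathfrak X|$ be the union of the closures of the points $\mathrm{sp}(x(u))$, for $u$ bad. It is closed, because the bad points lying over an open subset of $\mathfrak X$ form a compact set.

\begin{lem}\label{Away} The cohomology of $\cF$ on $U'/H_m$ is bounded, uniformly for all principal opens disjoint from $\mathfrak Y$.
\end{lem}

\begin{proof} Put $K=K_{m+c}$. By Hochschild-Serre for $K_0/K$, which is needed only in the degrees allowed by Lemma \ref{Amp}, it is enough to treat $V'_m/K$. Let $\cF'$ be the direct image of $\cF$ on $V'/K$. The equivalence relation $\mathcal R=V'\times B_m\subset V'\times V'$ is stable under $K\times K$. The diagonal exhibits $R\Gamma(V'/K,\cF')$ as a retract of the cohomology of $\mathcal R/(K\times K)$ with coefficients in $\mathrm{pr}_2^*\cF'$, the pullback as an $\cO^{\flat+}/t^N$-module.

The geometric stalks of the higher direct images along $\mathrm{pr}_1$ are almost finite sums of the groups in Proposition \ref{Local}, with $S\pi$ and $\theta^{-1}$ in place of $\pi$ and $\theta$. The points $u$ over $\mathfrak X\setminus\mathfrak Y$ form a compact set with no bad points, so one power of $t$ kills all these stalks. The Leray spectral sequence gives the result.
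\end{proof}

Consider the higher direct images of $\cF$ from $\PP^{n-1}_C/H_m$ to $|\mathfrak X|$. They are almost zero above degree $h+n-1$, and bounded outside $\mathfrak Y$. As \eqref{Big} is not bounded, $\mathfrak Y$ is not empty. This proves the first assertion of Theorem \ref{C}.

Let $e=\dim\mathfrak Y$. By Grothendieck's vanishing theorem on $\mathfrak Y$, the cohomology of $\cF$ is bounded above degree $h+n-1+e$. Thus
\[
i\geq n-1-e\ .
\]
Choose a bad point $u$ for which $\mathrm{sp}(x(u))$ has dimension $e$. The residue field of $x(u)$ then has residual transcendence degree at least $e$ over $C$. As $x(u)\in Z$, we get $e\leq\rho-1$. It remains to prove
\begin{equation}\label{Ranks}
r(\theta)+1+e\leq\dim\pi+\rho\ .
\end{equation}

Let $L'$ be the smallest base field over which $\Theta_u$, $\infty$ and $z(u)$ are defined. The fibres of $\cM\to\Omega$ are $D^\times$-torsors, so $u$ is defined over $L'$, and hence so are $\Theta$ and $x(u)$. Therefore $r(L')\geq r(L)+e$, which is the left side of \eqref{Ranks}.

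On the other hand, $r(\Theta_u)\leq\dim\pi$ by Proposition \ref{Dim}, and $z(u)$ is an eigenline of $\Theta_u(\infty)$. If all eigenspaces of $\Theta_u(\infty)$ have dimension $\leq\rho$, then adjoining $\infty$ and $z(u)$ raises $r$ by at most $1+(\rho-1)$. Otherwise, $\infty$ is one of the finitely many jumping points of $\Theta_u$, so it is already defined over the field of $\Theta_u$. The eigenspaces still have dimension $\leq\rho+1$, because the fibres of $\cO^n$ and $\cE$ at $\infty$ have a common stable subquotient of dimension $n-1$. So adjoining $z(u)$ raises $r$ by at most $\rho$. In both cases $r(L')\leq\dim\pi+\rho$. This proves \eqref{Ranks}, and with it Theorem \ref{C}.

\section{Consequences}

In this section, we prove Theorems \ref{A} and \ref{B} together. Let $\mathcal C$ be the class of all admissible representations of $G$, resp. of those whose singular support consists of nilpotent Higgs fields. Let $\beta_1>\cdots>\beta_{n-1}$ be as in the corresponding theorem, and put $\beta_n=-1$ and $\dim0=-\infty$. The class $\mathcal C$ is stable under the $S^a$. In the second case, it contains the representations of Theorem \ref{B}, by Proposition \ref{Nilp}.

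\begin{cor}\label{Lower} Let $\pi\in\mathcal C$ and $1\leq\rho\leq n$. If $\dim J^i(\pi)>\beta_\rho$, then
\[
i\geq n-\rho+\max\bigl(0,\dim J^i(\pi)-\dim\pi\bigr)\ .
\]
\end{cor}

\begin{proof} By Proposition \ref{Dim}, there is $\Theta\in\Sigma(J^i(\pi))$ with $r(\Theta)=\dim J^i(\pi)$. In the second case, $\Theta$ is nilpotent by the first part of Theorem \ref{C}. Corollary \ref{Bounds} gives $\rho(\Theta)\leq\rho$. Now apply the second part of Theorem \ref{C}.
\end{proof}

\begin{proof}[Proof of {\rm (i)}] The bound in degree $n-1-j$ is the case $\rho=j$ of the corollary. For the other degree, work modulo the Serre subcategory of representations of dimension $\leq\beta_j$, which is stable under the $S^a$.

Let $\pi'\in\mathcal C$ have dimension $\leq a$. By the corollary, $\dim J^i(\pi')-i\leq a-n+j$ whenever $J^i(\pi')$ is nonzero in the quotient category. So $S(J(\pi'))$ lies in degrees $\leq a-n+j$ there. By \eqref{Duality}, $J(S\pi'[a])$ lies in degrees $\leq n-2+j$. But $\pi=S(S\pi)$ is an iterated extension of the complexes $S\pi'[a]$ with $\pi'=S^a(\pi)$. Thus $J^{n-1+j}(\pi)$ is zero in the quotient category.
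\end{proof}

\begin{proof}[Proof of {\rm (ii)}] As the $\beta_j$ decrease, it is enough to show that $\depth\pi\leq\beta_j$ if $i=n-1+j$ is the largest degree with $J^i(\pi)\neq0$. Let $\delta=\dim J^i(\pi)$. By (i), there is $\rho>j$ with $\beta_\rho<\delta\leq\beta_{\rho-1}$.

In the spectral sequence $S^a(J^{-b}(\pi))\Rightarrow H^{a+b}(SJ(\pi))$, the term $S^\delta(J^i(\pi))$ has dimension $\delta$. It has no outgoing differentials, and the incoming ones start from terms of smaller dimension. So $H^{\delta-i}(SJ(\pi))$ has dimension $\geq\delta$. By \eqref{Duality}, some $J^b(S^a\pi)$ with $a+b=\delta-i+2n-2$ has dimension $>\beta_\rho$. Then $b\geq n-\rho$ by Corollary \ref{Lower}, and
\[
\depth\pi\leq a\leq\delta+(\rho-1-j)\leq\beta_{\rho-1}+(\rho-1-j)\leq\beta_j\ .\qedhere
\]
\end{proof}

\begin{proof}[Proof of optimality] Let $i=n-1-j$, and let $P$ be the standard parabolic with Levi $\GL_i(F)\times\GL_{j+1}(F)$. We take
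\[
\pi=\Ind_P^G\bigl(\pi_1\boxtimes(\kappa\circ\det)\bigr)\ .
\]
For Theorem \ref{A}, let $\pi_1$ and $\kappa$ be the spaces of locally constant functions on quotients of $\GL_i(F)$ and $F^\times$ by discrete cocompact subgroups. For Theorem \ref{B}, let $\pi_1$ be the space of locally constant functions on the flag variety of $\GL_i(F)$, and let $\kappa$ be trivial. In that case, $\pi$ is the reduction of the space of continuous functions on a partial flag variety of $G$, which has an infinitesimal character.

Restricted to a small open subgroup $K$, the representation $\pi$ is a finite sum of spaces of locally constant functions on quotients $K/K'$ of dimension $\delta=\beta_j$. By Poincar\'e duality for the groups $K'$, it is Cohen-Macaulay of dimension $\delta$.

For $\GL_{j+1}(F)$, the sheaf $\cF_{\kappa\circ\det}$ on $\PP^j$ is constant, cf. \cite[Proposition 4.7]{S}. By the projective bundle formula, its cohomology is equivariantly a direct sum of copies of one representation, placed in degrees $0,2,\ldots,2j$. The partial K\"unneth formula, \cite[Theorem 5.2]{HM}, expresses $J(\pi)$ as the image of this complex under a triangulated functor. Hence
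\[
J(\pi)=\bigoplus_{a=0}^jE[-2a]
\]
for some complex $E$. It is nonzero, because $\pi$ contains the constants. By \eqref{Duality}, $J(S^\delta\pi)$ has the same shape, with $E$ replaced by $E'=S(E)[\delta-2i]$. Also $E=S(E')[\delta-2i]$.

Outside the excluded case, $\beta_{j+l}\leq\delta-3l$ for $1\leq l\leq i$. So by (i), for each $l\geq0$, the cohomology of $E$ and of $E'$ has dimension $\leq\delta-3l$ in degree $i-l$, and dimension $\leq\delta$ in degree $i+l$.

Suppose that $\dim H^i(E)<\delta$. Then $S(E)$ lies in degrees $\leq\delta-i-1$, so $E'$ lies in degrees $\leq i-1$. But if one of $E$, $E'$ lies in degrees $\leq i-l$ with $l\geq1$, the same estimate shows that the other lies in degrees $\leq i-2l$. Iterating gives $E=0$, a contradiction. Thus $H^i(E)$ has dimension $\beta_j$, and it is a direct summand of both $J^{n-1-j}(\pi)$ and $J^{n-1+j}(\pi)$.
\end{proof}

\end{document}
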